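\documentclass[a4paper,11pt]{amsart}
\usepackage[left=1.0in,right=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{ThmInt}{Theorem}
\renewcommand{\theThmInt}{\Alph{ThmInt}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\Db{\mathrm D^{\mathrm b}}\def\Ku{\mathcal K\!u}\def\Kn{K_{\mathrm{num}}}
\def\ff{\mathfrak f}\def\fg{\mathfrak g}\def\bH{\bar H}\def\bh{\bar h}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

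\begin{document}

\title{Semiorthogonal decompositions of unnodal Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the semiorthogonal decompositions of the derived category of a complex Enriques surface without $(-2)$-curves: all components but one are generated by completely orthogonal exceptional objects. In particular, there are no phantoms and the Kuznetsov component is indecomposable. A decomposition with indecomposable components has $11$ or $9$ terms and both cases occur, so the Jordan--H\"older property fails on every such surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Among the minimal complex surfaces of Kodaira dimension zero, only Enriques surfaces have decomposable derived categories (see \cite{KO}). Let $X$ be a complex Enriques surface. Unless otherwise stated, we assume that $X$ is \emph{unnodal}, meaning that it contains no $(-2)$-curves. This holds outside a divisor in the moduli space. By a result of Zube \cite{Zu}, there is a semiorthogonal decomposition
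\[
\Db(X)=\langle\Ku(X,\cL),\cL\rangle,
\]
where $\cL$ is generated by ten completely orthogonal line bundles.

Li, Nuer, Stellari and Zhao \cite{LNSZ} showed that the \emph{Kuznetsov component} $\Ku(X,\cL)$ determines $X$, and Li, Stellari and Zhao \cite{LSZ} extended this to all Enriques surfaces. These theorems treat $\Ku(X,\cL)$ as the essential part of $\Db(X)$. They do not say whether it can be decomposed further, or whether $\Db(X)$ has decompositions of a different kind. The first question appears in \cite[Section 2.1]{LSZ}, for generic nodal surfaces, in connection with the Jordan--H\"older property.

We answer both questions for unnodal surfaces. Call an admissible subcategory \emph{elementary} if it is generated by a finite, possibly empty, set of completely orthogonal exceptional objects.

\begin{ThmInt}\label{thm:A}
Let $X$ be an unnodal complex Enriques surface. In every semiorthogonal decomposition of $\Db(X)$, all components except exactly one are elementary.
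\end{ThmInt}

The proof also determines which decompositions occur.

\begin{ThmInt}\label{thm:B}
Let $X$ be an unnodal complex Enriques surface.
\begin{enumerate}
\item $\Db(X)$ contains no phantom or quasi-phantom subcategory, and every exceptional collection in it is completely orthogonal.
\item A maximal exceptional collection has length $10$ or $8$, and both lengths occur. The indecomposable non-elementary admissible subcategories are precisely the orthogonals of the maximal exceptional collections.
\item Up to shifts, every exceptional collection of length $10$ is the image of a collection of line bundles under an autoequivalence.
\end{enumerate}
\end{ThmInt}

Thus $\Ku(X,\cL)$ is indecomposable. Up to autoequivalences there is just one other kind of indecomposable non-elementary component, and its numerical Grothendieck group is the even lattice $U^{\oplus2}$. The two kinds give decompositions of $\Db(X)$ into $11$ and $9$ indecomposable components, so the Jordan--H\"older property fails.

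The closest earlier result is Pirozhkov's classification of the admissible subcategories of $\Db(\mathbb P^2)$ in \cite{Pi}. It relies on anticanonical curves, which $X$ does not have. Other surfaces with $p_g=q=0$, such as determinantal Barlow surfaces \cite{BBKS} and the blow-up of $\mathbb P^2$ in ten general points \cite{Kr}, do carry phantoms. Earlier counterexamples to the Jordan--H\"older property are in \cite{BBS,Ku}.

Our method is variational. Given $\Db(X)=\langle\cA,\cB\rangle$, we choose generators $a\in\cA$ and $b\in\cB$ and minimize the mass of $a\oplus b$ over normalized Bridgeland stability conditions on $\Db(X)$. The vanishing $\RHom(b,a)=0$ yields a Morse-type inequality between the gradients of the two masses (Lemma \ref{lem:morse}), which one may view as a weighted form of Mukai's lemma. It pushes the minimum to the boundary of the stability manifold, where some exceptional objects lose their mass. The main difficulty is to show that the inequality survives along the boundary. This is Theorem \ref{thm:morse}. It implies that $a$ or $b$ has mass zero at the minimum, and Theorem \ref{thm:A} follows in the sharper form of Theorem \ref{thm:precise}.

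Several ingredients have precedents. Deforming a stability condition in order to simplify a given object goes back to Bayer and Bridgeland \cite{BB}. The boundary points we use are lax stability conditions in the sense of \cite{BPPW}, and those at which line bundles on $X$ become massless are studied by Robotis and Vilches \cite{RV}. Fan, Lee and Li \cite{FLL} use mass functions extended to such a boundary to study the topology of stability manifolds of K3 categories.

The hypothesis on $X$ makes the boundary a union of orthogonal hyperplanes. We do not prove Theorem \ref{thm:A} for nodal surfaces. For those we obtain only its numerical counterpart, Corollary \ref{cor:nodal}.

\section{Enriques surfaces and stability conditions}\label{sect:prelim}

This section fixes the notation and describes stability conditions on $X$ near the locus where exceptional objects become massless.

\subsection{Lattices}

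We write $E':=E\otimes\omega_X$, so that $\Hom(E,F[n])\cong\Hom(F,E'[2-n])^\vee$. The Mukai vector identifies $\Lambda:=\Kn(X)$ with the group of triples $(r,D,s)$, where $r\in\Z$, $D\in\Num(X)\cong U\oplus E_8(-1)$ and $s\in\frac r2+\Z$. The Euler form
\[
\chi\big((r,D,s),(r_1,D_1,s_1)\big)=rs_1+r_1s-D\cdot D_1
\]
is symmetric, odd and unimodular of signature $(10,2)$. We extend it $\C$-bilinearly. A class $e$ is \emph{exceptional} if $\chi(e,e)=1$.

If $\Db(X)=\langle\cA_1,\dots,\cA_m\rangle$, then each $\cA_i$ is admissible. Since $\chi$ is symmetric, $\Lambda$ is the orthogonal direct sum of the sublattices $\Lambda(\cA_i)$ spanned by the classes of objects of $\cA_i$.

Let $\varpi\colon Y\to X$ be the K3 cover and $\iota$ its involution. Write a homomorphism $Z\colon\Lambda\to\C$ as $Z=-\chi(x+iy,-)$ with $x,y\in\Lambda_\R$. The set of those $Z$ for which $x,y$ span a negative definite plane has two connected components. Let $\Omega$ be the one containing $x+iy=\exp(iH)$ for $H$ ample. Let $\Omega_0\subset\Omega$ be the connected open subset where $Z(e)\neq0$ for every exceptional class $e$.

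\begin{Lem}\label{lem:roots}
Let $Z\in\Omega$, and let $\delta\in\Kn(Y)$ satisfy $\chi(\delta,\delta)=2$ and $Z(\varpi_*\delta)=0$. Then $\delta=\varpi^*e$ for an exceptional class $e$.
\end{Lem}

\begin{proof}
Write $\delta=(r,c,s)$ and $\varpi_*\delta=(2r,D,s)$. From $\varpi^*\varpi_*\delta=\delta+\iota^*\delta$ we get $4rs-D^2=2+\chi(\delta,\iota^*\delta)$. So $\chi(\delta,\iota^*\delta)$ is even. Both classes lie in the positive definite lattice $\ker(Z\circ\varpi_*)$, hence this number is $-2$, $0$ or $2$.

In the first case $\iota^*\delta=-\delta$. Then $c^2=-2$ and $c$ is orthogonal to an invariant ample class, contradicting Riemann--Roch.

In the second case $D^2\equiv2\pmod 4$. Any such vector of $U\oplus E_8(-1)$ is congruent modulo $2$ to a root, so $(D+2M)^2=-2$ for some $M\in\Num(X)$. Then $(c+\varpi^*M)^2=-2$, so this class is effective up to sign. Its push-forward $D+2M$ has negative square, so $X$ contains a $(-2)$-curve, a contradiction.

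In the third case $\delta$ is invariant. Thus $\delta=(r,\varpi^*M,s)$ with $rs=M^2+1$ odd, and we take $e=(r,M,s/2)$.
\end{proof}

\subsection{Stability conditions}

We follow the notation of \cite{Br07}. In particular, $\phi^\pm_\sigma(E)$ are the extreme phases of the Harder--Narasimhan (HN) factors $E_j$ of $E$, and $m_\sigma(E)=\sum|Z(E_j)|$ is the mass. We use the following results.

\begin{itemize}
\item[(S1)] The distinguished component $\mathrm{Stab}^\dagger(Y)$ is a covering of the set of central charges on $\Kn(Y)$ whose real and imaginary parts span a $\chi$-negative plane with the orientation given by an ample class, and which vanish on no class $\delta$ with $\chi(\delta,\delta)=2$. The cohomologically trivial autoequivalences preserving $\mathrm{Stab}^\dagger(Y)$ act simply transitively on the fibres \cite[Theorem 1.1]{Br08}.
\item[(S2)] For a fixed object, semistability is a closed condition and stability is an open one \cite[Proposition 3.3]{BM11}. The mass is subadditive on distinguished triangles \cite[Proposition 3.3]{Ik}.
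\item[(S3)] If $\sigma\in\mathrm{Stab}^\dagger(Y)$, every $\delta\ne0$ with $\chi(\delta,\delta)\le2$ is the class of a $\sigma$-semistable object. This is \cite[Theorem 2.15]{BM14} for generic $\sigma$, and follows for all $\sigma$ by (S2).
\item[(S4)] An $\iota$-invariant stability condition on $Y$ induces one on $X$, for which $E$ is semistable of phase $\phi$ if and only if $\varpi^*E$ is \cite[Theorem 1.1]{MMS}.
\end{itemize}

By Lemma \ref{lem:roots}, the map $Z\mapsto Z\circ\varpi_*$ sends $\Omega_0$ into the base of the covering in (S1). Let $\Sigma$ be a connected component of the preimage of $\Omega_0$ which contains an invariant geometric stability condition. By uniqueness of lifts, every point of $\Sigma$ is invariant. Through (S4) we regard $\Sigma$ as a space of stability conditions on $X$. It is a covering of $\Omega_0$, it is preserved by $\widetilde{\mathrm{GL}}{}^+_2(\R)$, and its points are invariant under $E\mapsto E'$. Pushing forward the objects in (S3) gives the following.

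\begin{itemize}
\item[(S5)] If $\sigma\in\Sigma$ and $v\in\Lambda$ has $\chi(v,v)<0$, then $2v$ is the class of a $\sigma$-semistable object.
\end{itemize}

\subsection{Limits at the boundary}\label{subsect:limits}

Fix $Z_0\in\Omega$. The exceptional classes killed by $Z_0$ are $\pm e_1,\dots,\pm e_r$, where $r\geq0$ and the $e_k$ are orthonormal. Consider the central charges
\begin{equation}\label{eq:Z}
Z=Z_0+t+\sum_{k=1}^r\rho_ke^{i\pi\theta_k}\chi(e_k,-).
\end{equation}
Here $\theta\in\R^r$, and $z=(t,\rho)$ lies in the convex set where $t\in\Hom(\Lambda,\C)$ kills all $e_k$, $\|t\|<\epsilon$ and $0<\rho_k<\epsilon$. Below, $C$ denotes constants depending only on $Z_0$, and $\epsilon$ is small compared with $1/C$.

The quadratic form $\chi+c|Z_0\circ\varpi_*|^2$ on $\Kn(Y)_\R$ is positive definite for $c\gg0$. Together with Lemma \ref{lem:roots} this gives, as in \cite[Lemma 8.1]{Br08},
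\begin{equation}\label{eq:support}
\|\delta\|\le C\,|Z(\varpi_*\delta)|\qquad\text{if }\chi(\delta,\delta)\le2\text{ and }\delta\neq\pm\varpi^*e_k\text{ for all }k.
\end{equation}
In particular $Z\in\Omega_0$. A \emph{branch at $Z_0$} is a continuous lift $\sigma(z,\theta)\in\Sigma$ of the family \eqref{eq:Z}. Every $\sigma\in\Sigma$ whose central charge is close to $Z_0$ lies in a branch. We fix one.

\begin{Lem}\label{lem:light}
There are exceptional objects $L_k$ of class $e_k$ such that, for all $(z,\theta)$:
\begin{enumerate}
\item $L_k$ and $L_k'$ are $\sigma(z,\theta)$-stable of phase $\theta_k$;
\item $\RHom(L_k,L_k')=\C[-2]$, and $L_k\oplus L_k'$ is completely orthogonal to $L_j\oplus L_j'$ for $j\neq k$;
\item a $\sigma(z,\theta)$-stable object $E$ which is not a shift of some $L_k$ or $L'_k$ satisfies $\|[E]\|\le C|Z(E)|$.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{eq:support}, the stable factors of a semistable object on $Y$ of class $\varpi^*e_k$ have classes $\pm\varpi^*e_j$. Opposite classes cannot both occur, so the object is stable. Such an object $S_k$ exists at one point of the branch by (S3). By (S2) it is stable on the whole branch, and after an even shift its phase is $\theta_k$.

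Since $\chi(S_k,S_k)=2$, it is the only stable object with this class and phase. Hence it is $\iota$-invariant and, being simple, of the form $\varpi^*L_k$ (see \cite{Pl}). We have $\RHom(S_k,S_j)=\RHom(L_k,L_j\oplus L_j')$. For $j=k$ this is $\C\oplus\C[-2]$, so $L_k$ is exceptional by Serre duality. For $j\ne k$ it vanishes, because $\theta_k-\theta_j$ is arbitrary. This proves (1) and (2).

For (3), choose a stable subobject $F\subset\varpi^*E$ of the same phase. The adjoint map $\varpi_*F\to E$ is surjective. If $F$ is a shift of $S_k$, then $E$ is a shift of $L_k$ or $L_k'$. Otherwise $\varpi^*E$ is a quotient of $F\oplus\iota^*F$, and \eqref{eq:support} applies.
\end{proof}

We call $L_k$ and $L_k'$ the \emph{light objects} of the branch. Let $\cN_k$ be the triangulated subcategory generated by $L_k$ and $L'_k$, and set $\cN:=\bigoplus_k\cN_k$. The direct sums of copies of $L_k$ and $L_k'$ form the heart of a bounded t-structure on $\cN_k$.

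\begin{Lem}\label{lem:limit}
Let $\theta\in\R^r$ and $0\neq E\in\Db(X)$.
\begin{enumerate}
\item The limits $\phi^\pm_\theta(E):=\lim_{z\to0}\phi^\pm_{\sigma(z,\theta)}(E)$ exist and differ from $\phi^\pm_{\sigma(z,\theta)}(E)$ by at most $C\|z\|$. They are the extreme phases for a slicing $\cP_\theta$ which is invariant under $E\mapsto E'$.
\item If $0\le\eta_k-\theta_k\le u$ for all $k$, then $\phi_\theta^\pm(E)\le\phi^\pm_\eta(E)\le\phi^\pm_\theta(E)+u$.
\item Let $E_j\in\cP_\theta(\phi_j)$ be the HN factors of $E$. Then $Z_0(E_j)\in\R_{\ge0}e^{i\pi\phi_j}$. Setting
\[
w_\theta(E):=\sum_je^{-i\pi\phi_j}[E_j]\in\Lambda_\C,\qquad m_\theta(E):=Z_0(w_\theta(E))=\sum_j|Z_0(E_j)|,
\]
we have $m_{\sigma(z,\theta)}(E)=\re Z(w_\theta(E))+O(\|z\|^2)$ and $m_\theta(E)\le e^{C\|z\|}m_{\sigma(z,\theta)}(E)$.
\item The numbers $m_\theta(E)$ lie in a closed discrete subset of $\R$ which depends only on $Z_0$. Moreover $m_\theta(E)=0$ if and only if $E\in\cN$.
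\item In a heart $\cP_\theta[\phi-1,\phi)$ or $\cP_\theta(\phi-1,\phi]$, the objects killed by $Z_0$ are direct sums of shifts of light objects, and these shifts are simple objects of the heart.
\end{enumerate}
\end{Lem}

\begin{proof}
Consider a path in the branch. The stable factors of $E$ at one point stay stable nearby. So, locally, $\phi^+(E)$ is at most the largest of their phases, $\phi^-(E)$ is at least the smallest, and the mass of $E$ is at most the sum of their masses. Equality holds at the given point. By continuity, bounds on the rates of change for stable objects therefore integrate to bounds for $E$.

A light object has phase $\theta_k$ and mass $\rho_k$. For the other stable objects, the phase and the logarithm of the mass vary at rate at most $C\|dZ\|$. Keeping $\theta$ fixed, we find that $\phi^\pm(E)$ is $C$-Lipschitz in $z$, and that $m_{\sigma(sz,\theta)}(E)\le e^{C\|z\|}m_{\sigma(z,\theta)}(E)$ for $0<s\le1$. Varying $\theta$ instead, and then letting $z\to0$, gives (2).

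The number of HN factors of $E$ for $\sigma(sz,\theta)$ stays bounded as $s\to0$. Indeed, the light stable factors have only finitely many possible phases, and the others have mass bounded below. Choose $s_n\to0$ along which the phases converge, and merge the factors with the same limit. By the Lipschitz bound, the merged filtration is independent of $n\gg0$, and its factors $E_j$ satisfy $\phi_\theta^+(E_j)=\phi_\theta^-(E_j)$. This proves (1).

For small $z$, the mass of $E$ is the sum of the masses of the $E_j$, and the phases of $E_j$ are within $C\|z\|$ of $\phi_j$. Hence
\[
\cos(C\pi\|z\|)\,m_{\sigma(z,\theta)}(E_j)\le\re\big(e^{-i\pi\phi_j}Z(E_j)\big)\le m_{\sigma(z,\theta)}(E_j),
\]
and (3) follows.

Along a subsequence of the $s_n$, the classes $v$ of the stable factors which are not light are constant. So $m_\theta(E)$ is a finite sum of numbers $|Z_0(v)|$ with $0<\|v\|\le C|Z_0(v)|$, and the sum is empty exactly when $E\in\cN$. This gives (4).

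Finally, the objects of the heart killed by $Z_0$ are those with $m_\theta=0$. They form a Serre subcategory, which is semisimple by (4) and Lemma \ref{lem:light} (2).
\end{proof}

\section{A Morse inequality at the boundary}\label{sect:morse}

We keep a branch fixed. In this section we study the pairing
\[
\langle b,a\rangle_\theta:=\re\chi\big(\overline{w_\theta(b)},w_\theta(a)\big)
\]
for objects with $\RHom(b,a)=0$. We first show that it is non-negative. We then bound it below by the contribution of the classes $e_k$.

\subsection{Filtered complexes}

We work in the filtered derived categories of $X$ and of a point. An object is a bounded complex $K$ of vector bundles with a decreasing filtration $F^{\ge\lambda}K$, $\lambda\in\R$, by complexes of subbundles, going from $K$ to $0$ in finitely many steps. Duals, tensor products and $\RHom$ are again filtered. Serre duality holds in the filtered sense, as one checks on graded pieces. Using mapping cylinders, we regard an object of $\Db(X)$ as filtered by its HN filtration for $\cP_\theta$, with $\gr^\phi$ the factor of phase $\phi$.

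Let $K$ be a filtered complex of vector spaces. Its \emph{generators} are the elements of a homogeneous basis of $H^*(\gr K)$. A generator in $H^n(\gr^\lambda K)$ has \emph{height} $n+\lambda$. By Barannikov's normal form \cite{Ba}, $K$ is a direct sum of \emph{points} and \emph{bars}. A point has a single generator. A bar has two, of heights $\beta$ and $\beta^+>\beta+1$, and the differential maps the first to the second. For $s\in\R$ set
\[
\ff_s(K):=\bigoplus_nH^n(K/F^{\ge s-n}K),\qquad\fg_s(K):=\bigoplus_nH^{n+1}(F^{\ge s-n}K).
\]
These functors are cohomological, with $\ff_s(K[1])=\ff_{s+1}(K)$ and $\fg_s(K[1])=\fg_{s+1}(K)$. The connecting map $\ff_s(K)\to\fg_s(K)$ is an isomorphism when $K$ is acyclic. On a point or a bar they have dimension $1$ in the ranges below, and they vanish otherwise.
\begin{equation}\label{eq:table}
\begin{array}{l|c|c}
&\ff_s&\fg_s\\\hline
\text{point of height }\beta& s>\beta& s\le\beta-1\\
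\text{bar of heights }(y_1,1+y_2)& y_1<s\le y_2& y_1<s\le y_2
\end{array}
\end{equation}

For $a,b\in\Db(X)$, the heights of $\RHom(b,a)$ lie in $[0,2]$. This follows from Serre duality and the invariance of $\cP_\theta$ under $E\mapsto E'$. So its bars satisfy $0\le y_1<y_2\le1$. If $b_i$ and $a_j$ are the HN factors, of phases $\phi_i$ and $\phi_j$, then
\begin{equation}\label{eq:cos}
\langle b,a\rangle_\theta=\sum_{i,j}\chi(b_i,a_j)\cos\pi(\phi_j-\phi_i)=\sum\cos\pi\beta,
\end{equation}
where $\beta$ runs over the heights of the generators of $\RHom(b,a)$.

\begin{Lem}\label{lem:morse}
If $\RHom(b,a)=0$, then
\[
\langle b,a\rangle_\theta=\int_0^1\pi\sin(\pi s)\dim\ff_s(\RHom(b,a))\,ds\ge0.
\]
\end{Lem}

\begin{proof}
There are only bars, and each contributes $\cos\pi y_1-\cos\pi y_2$ to both sides.
\end{proof}

\subsection{Rotating a light object}\label{subsect:rotating}

Fix $a\in\Db(X)$, an index $k$ and $\theta\in\R^r$. Write $L:=L_k$, and let $S$ denote $L$ or $L'$. Put
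\[
f^S(x):=\dim\ff_x(\RHom(S,a)),\qquad g^S(x):=\dim\fg_x(\RHom(S,a)).
\]
Then $f^S(x)=0$ for $x\le0$ and $g^S(x)=0$ for $x>1$. For $0<x<1$, the heart $\cC_x:=\cP_\theta[\theta_k+x-1,\theta_k+x)$ contains $S$. Let $\cH_x$ be the direct sum of the cohomology objects of $a$ for this heart. Since $\Ext^{>2}$ vanishes on $\cC_x$, the definitions give
\begin{equation}\label{eq:fg}
f^S(x)=\dim\Hom(S,\cH_x),\qquad g^S(x)=\dim\Ext^2(S,\cH_x)=\dim\Hom(\cH_x,S').
\end{equation}
For $y\in[0,1]$ we define
\begin{gather*}
H^S(y):=\int_0^y\pi\sin\pi(y-x)\,f^S(x)\,dx,\qquad\bH^S(y):=\int_y^1\pi\sin\pi(x-y)\,g^S(x)\,dx,\\
\Gamma(y):=\re\big(e^{i\pi(\theta_k+y)}\chi(e_k,w_\theta(a))\big),\qquad A^S:=H^S-\bH^S+\Gamma.
\end{gather*}
Note that $H^S,\bH^S\ge0$ and $H^S(0)=\bH^S(1)=0$.

\begin{Lem}\label{lem:rotate}
Changing $\theta_k$ changes $w_\theta(a)$ by a multiple of $e_k$. It changes neither $m_\theta(a)$ nor the set of phases modulo $\Z$ of the HN factors of non-zero mass. In particular, $G^a_k(\theta_k):=\langle L_k,a\rangle_\theta$ is a function of $\theta_k$ alone. For $y\in[0,1]$,
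\begin{equation}\label{eq:rotate}
G_k^a(\theta_k+y)=\big(H^L+H^{L'}+\Gamma\big)(y),\qquad G_k^a(\theta_k+y-1)=\big(\bH^L+\bH^{L'}-\Gamma\big)(y).
\end{equation}
\end{Lem}

\begin{proof}
Checking on each HN factor, we have
\begin{equation}\label{eq:crofton}
w_\theta(a)=\frac{i\pi}2\int_0^1e^{-i\pi(\theta_k+x)}[\cH_x]\,dx.
\end{equation}
Let $\eta$ be obtained from $\theta$ by adding $y$ to $\theta_k$. The same formula computes $w_\eta(a)$, provided $\cC_x$ is replaced by $\cC_x^\eta:=\cP_\eta[\theta_k+x-1,\theta_k+x)$.

By Lemma \ref{lem:limit} (2), the heart $\cC^\eta_x$ lies in the extension closure of $\cC_x$ and $\cC_x[-1]$. It is therefore the tilt of $\cC_x$ at the torsion class $\cC_x\cap\cC_x^\eta[1]$. The objects of this class are killed by $Z_0$. By Lemma \ref{lem:limit} (5), the class is zero for $x>y$, and consists of the sums of copies of $L$ and $L'$ for $x\le y$. In the second case, \eqref{eq:fg} shows that $[\cH_x]$ changes by $-2(f^L(x)+f^{L'}(x))e_k$.

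If we add $y-1$ instead, we tilt in the opposite direction. The torsion-free class is zero for $x\le y$, and consists of the sums of copies of $L$ and $L'$ for $x>y$. In the second case $[\cH_x]$ changes by $-2(g^L(x)+g^{L'}(x))e_k$.

Substituting in \eqref{eq:crofton} gives the first claim and \eqref{eq:rotate}. The function $x\mapsto Z_0(\cH_x)$ is unchanged, and it determines the total mass carried by each phase modulo $\Z$.
\end{proof}

\begin{Lem}\label{lem:minimum}
The functions $A^S$ are non-decreasing, and $G_k^a$ attains its minimum on $\R$. If it does so at $\theta_k$, then $e^{i\pi\theta_k}\chi(e_k,w_\theta(a))$ is real, that is, $\Gamma(y)=G_k^a(\theta_k)\cos\pi y$.
\end{Lem}

\begin{proof}
We have $\Gamma(y)=\sum\cos\pi(\beta-y)$, summed over the generators of $\RHom(S,a)$. So $A^S$ can be computed on each summand using \eqref{eq:table}. Write $u_+:=\max\{u,0\}$. A bar contributes $0$. A point of height $\beta\le1$ contributes $\cos\pi(\beta-y)_+$. A point of height $\beta\ge1$ contributes $-\cos\pi(y+1-\beta)_+$. All these functions are non-decreasing.

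Write $G=G^a_k$, which is continuous by \eqref{eq:rotate}. The number of points is $\dim H^*(\RHom(S,a))$, independently of $\theta$. Bars contribute positively to \eqref{eq:cos}, so $G$ is bounded below.

Let $d(u):=G(u)-G(u-1)$. By \eqref{eq:rotate} we have $d(\theta_k+y)=A^L(y)+A^{L'}(y)$, so $d$ is non-decreasing on $\R$. When $\theta_k$ runs over $\Z$, only finitely many heights occur, by Lemma \ref{lem:rotate}. Hence $d$ takes finitely many values on $\Z$, and it is constant near $+\infty$ and near $-\infty$. Since $G$ is bounded below, the first constant is $\ge0$ and the second is $\le0$. So the infimum of $G$ may be computed on a compact interval.

The last claim holds because $G'(\theta_k)=\Gamma'(0)$, again by \eqref{eq:rotate}.
\end{proof}

The rest of the section is devoted to the following strengthening of Lemma \ref{lem:morse}.

\begin{Thm}\label{thm:morse}
Assume that $\RHom(b,a)=0$. Let $\theta\in\R^r$ and $I\subset\{1,\dots,r\}$ be such that, for each $k\in I$, the function $G_k^a$ is non-negative and attains its minimum at $\theta_k$. Then
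\[
\langle b,a\rangle_\theta\ge\sum_{k\in I}G_k^a(\theta_k)\,G_k^b(\theta_k).
\]
\end{Thm}

\subsection{Proof of Theorem \ref{thm:morse}}

The idea is to produce bars of $\RHom(b,a)$ from morphisms which factor through light objects. Below, $S$ runs over the objects $L_k$ and $L_k'$ with $k\in I$.

\subsubsection*{Step 1: approximating $b$ by light objects}
Decompose each $\RHom(S,b)$ into points and bars, and distribute these into two groups, $\RHom(S,b)=U^S\oplus V^S$. We require that
\begin{equation}\label{eq:condition}
\text{no $U^S$ has a generator of height $0$,\quad or\quad no $V^S$ has a generator of height $2$.}
\end{equation}
The functor $\RHom(S,-)$ has left adjoint $-\otimes S$ and right adjoint $-\otimes S'[2]$. So we get filtered morphisms
\[
M:=\bigoplus_SU^S\otimes S\longrightarrow b\longrightarrow Q:=\bigoplus_SV^S\otimes S'[2].
\]
We claim that, for $0<s<1$,
\begin{equation}\label{eq:sandwich}
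\dim\ff_s(\RHom(b,a))\ge\dim\ff_s(\RHom(Q,a))+\dim\fg_s(\RHom(M,a)).
\end{equation}

First, the composition $M\to Q$ is zero. By adjunction and Lemma \ref{lem:light} (2), it is given by morphisms $U^S\oplus U^{S'}[-2]\to V^S$. The first component vanishes by construction. The second vanishes because, by \eqref{eq:condition}, every height of $U^{S'}[-2]$ exceeds every height of $V^S$.

Next, let $\tilde b$ be the fibre of $b\to Q$. A generator of $V^S$ of height $\beta$ contributes to some $\gr^\phi Q$ a shift of $S'$ of phase $\phi+2-\beta\ge\phi$. The summands of $\gr^\phi Q$ lying in the heart $\cP_\theta[\phi,\phi+1)$ are simple, and the components of the map from $\gr^\phi b$ to isomorphic summands are linearly independent. So $\gr^\phi b$ surjects onto their sum. The other summands have phase at least $\phi+1$. It follows that $\gr^\phi\tilde b\in\cP_\theta(\ge\phi)$, and hence all heights of $\RHom(\tilde b,a)$ are $\ge0$. Thus $\ff_{s-1}(\RHom(\tilde b,a))=0$, and
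\[
\ff_s(\RHom(Q,a))\longrightarrow\ff_s(\RHom(b,a))
\]
is injective.

Dually, let $\hat b$ be the cone of $M\to b$. A generator of $U^S$ of height $\beta$ contributes to some $\gr^\phi M$ a shift of $S$ of phase $\phi-\beta$. The sum of the summands lying in $\cP_\theta(\phi-1,\phi]$ injects into $\gr^\phi b$, so $\gr^\phi\hat b\in\cP_\theta(\le\phi)$. By Serre duality, all heights of $\RHom(\hat b,a)$ are $\le2$. Thus $\fg_{s+1}(\RHom(\hat b,a))=0$, and
\[
\fg_s(\RHom(b,a))\longrightarrow\fg_s(\RHom(M,a))
\]
is surjective.

As $\RHom(b,a)$ is acyclic, the connecting map identifies the target of the injection with the source of the surjection. Their composition is zero by naturality. This proves \eqref{eq:sandwich}.

\subsubsection*{Step 2: the contribution of each summand}
Integrate \eqref{eq:sandwich} against $\pi\sin(\pi s)\,ds$. By Lemma \ref{lem:morse}, the left side becomes $\langle b,a\rangle_\theta$. The right side becomes a sum of non-negative terms, one for each point or bar of each $\RHom(S,b)$. We bound these terms using the functions attached to $a$ in Section \ref{subsect:rotating}.

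A point of $V^S$ of height $1+y$ contributes $f^{S'}(s-1+y)$ to \eqref{eq:sandwich}, which integrates to $H^{S'}(y)$. A point of $U^S$ of height $y$ contributes $g^S(s+y)$, which integrates to $\bH^S(y)$. Here $y\in[0,1]$.

A bar of heights $(y_1,1+y_2)$ gives a summand $K$ of $\RHom(Q,a)$ or of $\RHom(M,a)$. It sits in a triangle $K_1\to K\to K_2$, where $K_1$ and $K_2$ correspond to the first and second generator. There are exact sequences
\[
\ff_s(K)\to\ff_s(K_2)\to\ff_{s+1}(K_1),\qquad\fg_{s-1}(K_2)\to\fg_s(K_1)\to\fg_s(K).
\]
By the first, a bar of $V^S$ contributes at least $H^{S'}(y_2)-H^{S'}(y_1)$. By the second, a bar of $U^S$ contributes at least $\bH^S(y_1)-\bH^S(y_2)$.

We now use two distributions, both satisfying \eqref{eq:condition}. In the first, $U^S$ consists of the points with height in $(0,1]$. In the second, $V^S$ consists of the points with height in $(1,2)$. Averaging, we find that $\langle b,a\rangle_\theta$ is at least the sum of the following quantities over all summands of all the $\RHom(S,b)$.
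\begin{equation}\label{eq:contributions}
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l}
\text{bar of heights }(y_1,1+y_2)&\frac12(H^{S'}-\bH^S)(y_2)-\frac12(H^{S'}-\bH^S)(y_1)\\
\text{point of height }y\in(0,1]&\bH^S(y)\\
\text{point of height }1+y\in(1,2)&H^{S'}(y)\\
\text{point of height }0&\frac12\bH^S(0)\\
\text{point of height }2&\frac12H^{S'}(1)
\end{array}
\end{equation}

\subsubsection*{Step 3: two auxiliary functions}
Fix $k\in I$, and put $L:=L_k$ and $\gamma:=G_k^a(\theta_k)\ge0$. By Lemma \ref{lem:minimum}, $\Gamma(y)=\gamma\cos\pi y$.

\begin{Lem}\label{lem:potential}
There are functions $\psi_L,\psi_{L'}\colon[0,1]\to\R$ with $\psi_L+\psi_{L'}=-\Gamma$ such that, for $S=L,L'$:
\begin{enumerate}
\item $H^{S'}-\bH^S-2\psi_S$ is non-decreasing;
\item $-\bH^S\le\psi_S\le H^{S'}$;
\item $-\psi_S(0)=\psi_S(1)\le\frac12\min\{H^{S'}(1),\bH^S(0)\}$.
\end{enumerate}
\end{Lem}

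\begin{proof}
Put $h_S:=H^S(1)$ and $\bh_S:=\bH^S(0)$. By \eqref{eq:rotate} and the minimality of $\gamma$,
\begin{equation}\label{eq:p1}
H^L+H^{L'}+\Gamma\ge\gamma,\qquad\bH^L+\bH^{L'}-\Gamma\ge\gamma.
\end{equation}
Since $A^S$ is non-decreasing, $\gamma-\bh_S\le A^S\le h_S-\gamma$. From these bounds and the endpoint values of \eqref{eq:p1} we get
\begin{equation}\label{eq:p2}
h_L+h_{L'}\ge2\gamma,\qquad\bh_L+\bh_{L'}\ge2\gamma,\qquad h_S+\bh_S\ge2\gamma.
\end{equation}
Subtracting $A^{S'}$ from the first inequality in \eqref{eq:p1}, or adding $A^S$ to the second, we also get
\begin{equation}\label{eq:p3}
H^S+\bH^{S'}\ge\max\{0,\ 2\gamma-h_{S'},\ 2\gamma-\bh_S\}.
\end{equation}
Now define
\[
W_S:=\min\big\{H^S-(\gamma-h_{S'})_+,\ \ \bH^S-\Gamma-(\gamma-\bh_{S'})_+\big\},\qquad\psi_S:=\tfrac12(W_{S'}-W_S-\Gamma).
\]
Clearly $\psi_L+\psi_{L'}=-\Gamma$.

The two entries of the minimum differ by $A^S$ plus a constant. Hence $H^S-W_S$ and $W_S+\Gamma-\bH^S$ are non-decreasing. The function in (1) is $(H^{S'}-W_{S'})+(W_S+\Gamma-\bH^S)$, so (1) holds.

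Next, $W_L+W_{L'}+\Gamma\ge0$. If both minima are attained at the first entry, this follows from \eqref{eq:p1}, because $(\gamma-h_L)_++(\gamma-h_{L'})_+\le\gamma$ by \eqref{eq:p2}. The same argument works if both are attained at the second entry. In the mixed case it follows from \eqref{eq:p3}. Therefore $-W_S-\Gamma\le\psi_S\le W_{S'}$, which gives (2).

Finally, put $n_S:=\min\{h_S,\bh_{S'}\}$ and $\mu_S:=\min\{\gamma,n_S\}$. By \eqref{eq:p2} we have $n_L+n_{L'}\ge2\gamma$, $W_S(1)=\mu_S$ and $W_S(0)=\mu_{S'}-\gamma$. Hence
\[
-2\psi_S(0)=2\psi_S(1)=\mu_{S'}-\mu_S+\gamma.
\]
This equals $\mu_{S'}$ if $n_S\ge\gamma$, and it is at most $2\gamma-n_S$ otherwise. In both cases it is at most $n_{S'}$, which proves (3).
\end{proof}

\subsubsection*{Step 4: conclusion}
By Lemma \ref{lem:potential} (3), we can extend $\psi_S$ to $\R$ so that $\psi_S(y+1)=-\psi_S(y)$. The lemma then says that each entry of \eqref{eq:contributions} is at least the sum of $-\psi_S(\beta)$ over the heights $\beta$ of the corresponding summand.

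Let $b_j\in\cP_\theta(\phi_j)$ be the HN factors of $b$. Summing over all generators of $\RHom(S,b)$ gives $-\sum_j\chi(e_k,b_j)\psi_S(\phi_j-\theta_k)$. Adding the results for $S=L$ and $S=L'$, we obtain
\[
\gamma\sum_j\chi(e_k,b_j)\cos\pi(\phi_j-\theta_k)=G_k^a(\theta_k)\,G_k^b(\theta_k).
\]
The sum over $k\in I$ proves Theorem \ref{thm:morse}.\qed

\section{Proof of the main results}\label{sect:proof}

We first determine the admissible subcategories all of whose objects are massless. We then show that one side of any decomposition is of this kind, and draw the consequences.

\subsection{Massless admissible subcategories}

\begin{Prop}\label{prop:massless}
Fix a branch, and let $\cA$ be an admissible subcategory of $\Db(X)$ contained in $\cN$. Then $\cA$ is generated by light objects, at most one from each pair $\{L_k,L_k'\}$.
\end{Prop}

\begin{proof}
We have $\cA=\bigoplus_k(\cA\cap\cN_k)$. Fix $k$ with $\cA\cap\cN_k\ne0$, and put $L=L_k$. An object $a\in\cN_k$ has cohomology objects $H^i(a)$, which are sums of copies of $L$ and $L'$, and connecting classes $d\in\Ext^2(H^i(a),H^{i-1}(a))$. As in \cite{IU}, consider the spectral sequence
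\[
E_2^{p,q}=\bigoplus_i\Ext^p(H^i(a),H^{i+q}(a_1))\Longrightarrow\Hom(a,a_1[p+q]).
\]
Only $p=0,2$ occur. So every endomorphism of $(H^*(a),d)$ lifts to $a$, and this pair is indecomposable whenever $a$ is. The pair is a representation of a disjoint union of two linearly oriented quivers of type $A$. Hence an indecomposable object is a \emph{string}: its cohomology objects are alternately $L$ and $L'$ in an interval of degrees, and all connecting classes between them are non-zero. For a string $a$, the spectral sequence shows that $\RHom(L\oplus L',a)$ has total dimension $2$.

We claim that the strings in $\cA\cap\cN_k$ have bounded length. Choose $v\in\Lambda$ with $\chi(v,v)<0$ and $\chi(e_k,v)<0$. Take a point of the branch with $t=0$, $\rho$ small, and all $\pi\theta_j$ equal to an argument of $Z_0(v)$. By (S5) there is a semistable object of class $2v$ and phase $\theta_k$. One of its stable factors $F$ has $\chi(e_k,F)<0$. Then $\RHom(F,L)$ and $\RHom(F,L')$ are non-zero and concentrated in degree $1$. So the total dimension of $\RHom(F,a)$ is at least the length of the string $a$.

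On the other hand, admissibility provides $F_\cA\in\cA$ with $\RHom(F,a)=\RHom(F_\cA,a)$ for all $a\in\cA$. The object $F_\cA$ is an iterated extension of finitely many shifts of light objects. So this dimension is bounded independently of the string $a$, and the claim follows.

Call the cohomology objects of highest and lowest degree the \emph{top} and the \emph{bottom} of a string. Suppose that the bottom of $a$ is not isomorphic to the top of $a_1$, and shift $a_1$ so that its top lies one degree below the bottom of $a$. The non-zero $\Ext^2$ class between them survives to a morphism $a\to a_1[1]$, whose fibre is the concatenated string. Apply this, in both orders, to a longest string in $\cA\cap\cN_k$ and an arbitrary one, possibly the same. It follows that the tops and bottoms of all strings in $\cA\cap\cN_k$ are isomorphic, say to $L$.

Suppose that such a string $a$ occupies the degrees $[p,q]$ with $p<q$. The cone of
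\[
a\to H^q(a)[-q]\cong H^p(a)[-q]\to a[p-q]
\]
lies in $\cA$, and has $H^{q-2}=L'$ and $H^{q-1}=0$. So one of its summands is a string with top $L'$, a contradiction. Hence $\cA\cap\cN_k=\langle L\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

The following statement is the sharper form announced in the introduction.

\begin{Thm}\label{thm:precise}
Let $\Db(X)=\langle\cA,\cB\rangle$. There are $Z_0\in\Omega$ and a branch at $Z_0$ such that $\cA$ or $\cB$ is generated by light objects, at most one from each pair $\{L_k,L_k'\}$.
\end{Thm}

\begin{proof}
Choose a classical generator of $\Db(X)$ such that the classes of its direct summands span $\Lambda$. Let $a\in\cA$ and $b\in\cB$ be its components. They generate $\cA$ and $\cB$ as thick subcategories, and $\RHom(b,a)=0$. By Lemma \ref{lem:limit} (4) and Proposition \ref{prop:massless}, it suffices to find a branch with $m_\theta(a)=0$ or $m_\theta(b)=0$.

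\smallskip
\emph{Step 1: minimizing the mass.} Call $Z=-\chi(x+iy,-)$ \emph{normalized} if $x,y$ are orthonormal for $-\chi$. Let $\mu$ be the infimum of $m_\sigma(a\oplus b)$ over all $\sigma\in\Sigma$ with normalized central charge, and take a minimizing sequence $\sigma_n$. The mass of $a\oplus b$ bounds $|Z|$ on a spanning set of $\Lambda$. So we may assume that the central charges converge to a normalized $Z_0\in\Omega$.

For large $n$, the point $\sigma_n$ lies in a branch at $Z_0$, which may depend on $n$. In that branch $m_\theta(a\oplus b)\le\mu+o(1)$, by Lemma \ref{lem:limit} (3). By the discreteness in Lemma \ref{lem:limit} (4), one of these branches satisfies $m_\theta(a\oplus b)\le\mu$. We fix it. By Lemma \ref{lem:rotate}, the inequality holds for every $\theta$.

Write $\Lambda_\R=P\oplus R\oplus T$ as an orthogonal sum, where $P$ is the negative plane of $Z_0$ and $R$ is spanned by the $e_k$. The form $\chi$ is positive definite on $R$ and $T$. In \eqref{eq:Z} take $t=\chi(\xi,-)$ with $\xi\in T_\C$. Then $Z$ becomes normalized after acting by a matrix of the form $1+O(\|z\|^2)$. Hence $m_{\sigma(z,\theta)}(a\oplus b)\ge\mu-O(\|z\|^2)$. Comparing with Lemma \ref{lem:limit} (3), we get
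\[
\re\chi\big(\xi,w_\theta(a)+w_\theta(b)\big)+\sum_k\rho_k\big(G_k^a(\theta_k)+G_k^b(\theta_k)\big)\ge0
\]
for all $\xi$, all $\rho_k>0$ and all $\theta$. Therefore
\begin{equation}\label{eq:critical}
w_\theta(b)_T=-w_\theta(a)_T\qquad\text{and}\qquad G_k^a+G_k^b\ge0\ \text{ for all }k.
\end{equation}

\smallskip
\emph{Step 2: applying the Morse inequality.} Choose each $\theta_k$ to minimize $G_k^a$, and let $I$ be the set of $k$ with $G_k^a(\theta_k)\ge0$. For $k\notin I$ we have $G_k^a(\theta_k)G_k^b(\theta_k)<0$, by \eqref{eq:critical}. So Theorem \ref{thm:morse} gives
\[
\langle b,a\rangle_\theta\ge\sum_{k=1}^rG_k^a(\theta_k)G_k^b(\theta_k).
\]
By the last claim of Lemma \ref{lem:minimum}, the right side is exactly the contribution of $R$ to $\langle b,a\rangle_\theta$. Thus the contributions of $P$ and $T$ have a non-negative sum. On $P$ we have $\chi(u,v)=-\re(\overline{Z_0(u)}Z_0(v))$. Using \eqref{eq:critical}, we obtain
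\[
-\sum_{i,j}m_\theta(b_i)\,m_\theta(a_j)\cos^2\pi(\phi_j-\phi_i)-\chi\big(\overline{w_\theta(a)_T},w_\theta(a)_T\big)\ge0,
\]
where $b_i$ and $a_j$ are the HN factors. Every term must vanish.

If $a$ or $b$ has mass zero, we are done. Otherwise, after rotating $Z_0$ and the branch, the factors of $a$ of non-zero mass have phases in $\Z$, and those of $b$ have phases in $\frac12+\Z$.

\smallskip
\emph{Step 3: excluding the remaining case.} By Lemma \ref{lem:rotate}, this property does not depend on $\theta$, so we may take all $\theta_k=\frac58$. The function $-\im(e^{-i\pi\phi}Z_0)$ is additive and non-negative on the heart $\cP_\theta[\phi-1,\phi)$. Hence the objects whose factors of non-zero mass have phases in $\phi+\Z$ form a thick subcategory. So the property extends from $a$ and $b$ to all objects of $\cA$ and $\cB$.

Choose $v\in\Lambda$ with $\chi(v,v)<0$ and $\arg Z_0(v)$ close to $\pi/4$. By (S5) and Lemma \ref{lem:limit} (1), there is a non-zero $F\in\cP_\theta(\frac18,\frac38)$. Its decomposition triangle gives an exact sequence
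\[
H^0(F_\cB)\to F\to H^0(F_\cA)
\]
in the heart $\cP_\theta[-\frac14,\frac34)$. The phases of $H^0(F_\cB)$ lie in $\{\frac12,\frac58\}$, so the first map is zero. The phases of $H^0(F_\cA)$ lie in $\{0,\frac58\}$, so $F$ embeds in the factor of phase $\frac58$. This factor is a sum of light objects. By Lemma \ref{lem:limit} (5), so is $F$, which contradicts $\phi^+_\theta(F)<\frac38$.
\end{proof}

Theorem \ref{thm:A} now follows. Let $\cA$ be any admissible subcategory, and apply Theorem \ref{thm:precise} to $\langle\cA,{}^\perp\!\cA\rangle$. Either $\cA$ is elementary, and then $\Lambda(\cA)$ is positive definite, or ${}^\perp\!\cA$ is elementary, and then $\Lambda(\cA)$ contains a negative plane. Since $\Lambda$ has signature $(10,2)$, the second alternative holds for exactly one component of any decomposition.\qed

\subsection{Proof of Theorem \ref{thm:B}}

The alternative just established shows that $\Lambda(\cA)\neq0$ whenever $\cA\ne0$. So there are no phantoms or quasi-phantoms. The Gram matrix of an exceptional collection is symmetric and unitriangular, hence the identity. The collection therefore generates an elementary subcategory, in which the only exceptional objects are the shifts of the orthogonal generators. This proves (1).

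\begin{Lem}\label{lem:extend}
Let $E_1,\dots,E_n$ be an exceptional collection, with $n\ge0$.
\begin{enumerate}
\item For every $Z\in\Omega$ killing all $[E_i]$, there is a branch at $Z$ in which the $E_i$ are shifts of light objects.
\item Every orthonormal system in $\Lambda$ containing the $[E_i]$ consists of the classes of an exceptional collection containing the $E_i$.
\end{enumerate}
\end{Lem}

\begin{proof}
The set $\Omega_E$ of all $Z\in\Omega$ killing the $[E_i]$ is connected. Let $O\subset\Omega_E$ consist of the limits of central charges of points of $\Sigma$ at which all $E_i$ are stable. It is closed, and it is non-empty by Theorem \ref{thm:precise}. If $Z\in O$, then Lemma \ref{lem:light} (3) shows that the $E_i$ are shifts of light objects of a branch at $Z$. They are then stable on this whole branch, so $O$ is open. Hence $O=\Omega_E$, which proves (1).

For (2), apply (1) to some $Z$ killing the whole system, and add one light object, suitably shifted, for each new class.
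\end{proof}

Let $\cK$ be a non-elementary admissible subcategory. It is the right orthogonal of an exceptional collection, of length $n$ say, and $\Lambda(\cK)$ is unimodular of signature $(10-n,2)$. By Theorem \ref{thm:A}, $\cK$ is decomposable if and only if it contains an exceptional object, that is, if and only if the collection is not maximal. By Lemma \ref{lem:extend} (2), this happens exactly when $\Lambda(\cK)$ contains an exceptional class.

By the classification of indefinite unimodular lattices, there is no such class in exactly two cases: $n=10$, or $n=8$ and $\Lambda(\cK)\cong U^{\oplus2}$. Both occur, by Lemma \ref{lem:extend} (2) and the isometries
\[
\Lambda\cong\langle1\rangle^{\oplus10}\oplus\langle-1\rangle^{\oplus2}\cong\langle1\rangle^{\oplus8}\oplus U^{\oplus2}.
\]
This proves (2).

For (3), let $E_1,\dots,E_{10}$ be an exceptional collection with classes $e_i$. Complete these to an orthogonal basis of $\Lambda$ by vectors $u_1,u_2$ of square $-1$. The vector $v:=\sum e_i+3u_1+u_2$ is isotropic and characteristic. So is $(0,0,1)$, hence $v\equiv(0,0,1)$ modulo $2\Lambda$. Thus $v_0:=\frac12\varpi^*v$ lies in the invariant part $N=U\oplus\Num(X)(2)$ of the Mukai lattice of $Y$.

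Since $\chi(v_0,\varpi^*e_1)=1$, these two vectors span a hyperbolic plane. Its complement in $N$ has the signature and discriminant form of $\Num(X)(2)$. An indefinite even $2$-elementary lattice is determined by these data, and its isometries surject onto those of its discriminant form \cite[Theorems 3.6.2 and 3.6.3]{Ni}. So some isometry of $N$ sends $v_0$ to $(0,0,1)$ and is trivial on the discriminant group. Composing with $-1$ on $\Num(X)(2)$ if necessary, and extending by the identity on $N^\perp$, we get an orientation-preserving Hodge isometry which commutes with $\iota$. By \cite[Theorem 1.2 (ii)]{MMS}, every such isometry is induced by a lift of an autoequivalence of $\Db(X)$.

We may therefore assume that $v=(0,0,1)$. Then $e_i$ has rank $\chi(v,e_i)=1$, so it is the class of a line bundle $M_i$. For $i\ne j$, the difference of the first Chern classes has square $-2$. As $X$ is unnodal, the $M_i$ are completely orthogonal.

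Choose $Z\in\Omega$ killing all $e_i$. By Lemma \ref{lem:extend} (1), each of the two collections consists of shifts of light objects of some branch at $Z$. Take points $\sigma$ and $\tau$ of these two branches with the same central charge. By (S1), a unique cohomologically trivial autoequivalence of $\Db(Y)$ maps $\sigma$ to $\tau$. By uniqueness it commutes with $\iota^*$, so it descends to $X$ by \cite[Theorem 4.5]{BrM}. The descended autoequivalence maps light objects to shifts of light objects, hence each $E_i$ to a shift of $M_i$ or $M_i'$. This proves (3).\qed

\medskip
We end with two consequences. The first frees the Refined Derived Torelli Theorem, for unnodal surfaces, from the choice of line bundles.

\begin{Cor}
Let $X_1$ and $X_2$ be unnodal complex Enriques surfaces, and let $\cK_i\subset\Db(X_i)$ be non-elementary admissible subcategories with $\Lambda(\cK_1)\not\cong U^{\oplus2}$. If there is an equivalence $\cK_1\cong\cK_2$ of Fourier--Mukai type, then $X_1\cong X_2$.
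\end{Cor}

\begin{proof}
We have $\Lambda(\cK_1)\cong\langle1\rangle^{\oplus m}\oplus\langle-1\rangle^{\oplus2}$ for some $m$. By Lemma \ref{lem:extend}, $\cK_1$ contains an exceptional collection of length $m$. Passing to the orthogonals of this collection and of its image, we may assume $m=0$. By Theorem \ref{thm:B} (3), after applying autoequivalences each $\cK_i$ is a Kuznetsov component. The main theorem of \cite{LSZ} says that Enriques surfaces with Fourier--Mukai equivalent Kuznetsov components are isomorphic.
\end{proof}

\begin{Cor}\label{cor:nodal}
Let $X$ be any complex Enriques surface, possibly nodal. In every semiorthogonal decomposition of $\Db(X)$, the lattices of all components but one have an orthonormal basis. In every semiorthogonal decomposition of $\Ku(X,\cL)$, all components but one have zero lattice.
\end{Cor}

\begin{proof}
Put $X$ in a smooth projective family, over an irreducible base, whose general fibre is unnodal. By \cite{BOR}, a semiorthogonal decomposition of a fibre extends over an \'etale neighbourhood. The induced decomposition of $\Lambda$ is locally constant, since it is given by the cohomology classes of the projection kernels. The first claim now follows from Theorem \ref{thm:A}. The second follows from the first, because $\Lambda(\Ku(X,\cL))$ is negative definite.
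\end{proof}

\end{document}
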